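\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[hcentering,top=1.5in,total={5.9in,8.2in}]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\dfn}[1]{{\em #1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Bounded stabilization of Legendrian links]{Bounded stabilization of Legendrian links\\ and the simplification of grid diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every link type in the standard contact $3$--sphere, or in any tight lens space, is Legendrian and transversely simple up to a bounded number of stabilizations. Up to contactomorphism, the same holds in every tight atoroidal rational homology sphere. It follows that any grid diagram or closed braid can be taken to a minimal one with a number of stabilizations that depends only on its link type.
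\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Fuchs and Tabachnikov \cite{FT} showed that Legendrian knots with the same smooth type and classical invariants become Legendrian isotopic after sufficiently many stabilizations. For some knot types no stabilization is needed. This was proved for the unknot by Eliashberg and Fraser \cite{EF}, for torus knots and the figure eight knot by Etnyre and Honda \cite{EH}, and for rational unknots in tight lens spaces by Min \cite{Min}. In general stabilizations cannot be avoided \cite{Ch}, and Etnyre, LaFountain and Tosun \cite{ELT} showed that the number required is unbounded as the knot type varies.

For a fixed knot type in $S^3$, Colin, Giroux and Honda \cite{CGH} proved that there are finitely many Legendrian representatives with each value of $\tb$. This gives a bound on the number of stabilizations, but the bound depends on $\tb$. It would be uniform if the knot type had only finitely many non-destabilizable representatives. Etnyre and Ng \cite[Question~61]{EN} asked about this finiteness, and Dynnikov and Prasolov \cite{DP1,DP2} identified it as a way to extend Dynnikov's monotonic simplification theorem \cite{Dy} from the unknot to all links.

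In Theorems~\ref{thm:lens} and~\ref{thm:general} we prove the uniform bound for every link type, with no assumption on its non-destabilizable representatives. In Theorem~\ref{thm:grid} we deduce that monotonic simplification works for all links once a bounded number of stabilizations is allowed.

The idea is to find, in any sequence of representatives with $\tb\to-\infty$, one fixed Legendrian tangle that can be improved by a smooth isotopy. The theorem of Fuchs and Tabachnikov, applied to this one tangle, gives a cost that does not depend on the representative. The stabilizations spent on an improvement are recovered afterwards and can be used again. To find the tangle, we put the link in the $1$--skeleton of a triangulation and show that the twisting accumulates along tori. This step (Section~\ref{sec:normal}) follows the method of Colin, Giroux and Honda \cite{CGH}. We give the proof because they minimize the twisting of the whole $1$--skeleton, which we cannot do without changing the link. In Section~\ref{sec:shorten} we locate the tangle near a compressing disk of these tori and improve it.

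\subsection{Legendrian and transverse links}
Links are oriented, with numbered components, and the rational classical invariants $\tb_\Q$ and $\rot_\Q$ of \cite{BE} are taken component by component. We write $S^N(L)$ for the result of $N$ positive and $N$ negative stabilizations on each component of $L$. A \dfn{stabilization} of $L$ is the result of any number of stabilizations, possibly none.

\begin{theorem}\label{thm:lens}
Let $\xi$ be a tight contact structure on $S^3$ or on a lens space $L(p,q)$ with $p>q>0$, and let $\K$ be a link type. There are an integer $N$ and a Legendrian link $L_*$ such that, for every Legendrian representative $L$ of $\K$, the link $S^N(L)$ is Legendrian isotopic to a stabilization of $L_*$.

In particular, if two representatives $L$ and $L'$ have the same classical invariants, then $S^N(L)$ and $S^N(L')$ are Legendrian isotopic.
\end{theorem}

By \cite{ELT}, the dependence of $N$ on $\K$ cannot be removed. Our proof uses a compactness argument and gives no estimate for $N$.

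\begin{corollary}\label{cor:transverse}
With $\xi$, $\K$ and $N$ as above, any two transverse representatives of $\K$ with the same self-linking numbers become transversely isotopic after $N$ stabilizations of each component.
\end{corollary}

Most of the argument applies to many more manifolds. Let $\Cont_0(M,\xi)$ be the group of coorientation preserving contactomorphisms that are smoothly isotopic to the identity. Two Legendrian links are \dfn{coarsely equivalent}, written $L\sim L'$, if they lie in the same orbit of this group.

\begin{theorem}\label{thm:general}
Let $\xi$ be a tight contact structure on a rational homology sphere $M$ that contains no incompressible torus. Then Theorem~\ref{thm:lens} holds for every link type in $(M,\xi)$, with coarse equivalence in place of Legendrian isotopy. If $\pi_0(\Cont_0(M,\xi))$ is finitely generated, it holds up to Legendrian isotopy.
\end{theorem}

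For lens spaces, we pass from coarse equivalence to isotopy by means of Min's classification of Legendrian rational unknots.

\subsection{Grid diagrams and closed braids}
Any two grid diagrams of a link in $S^3$ are related by \dfn{elementary moves}: cyclic permutations, commutations, stabilizations and destabilizations \cite{Cr,Dy}. Only stabilizations increase the size of the grid. Dynnikov \cite{Dy} proved that every grid diagram of the unknot can be taken to the trivial one without stabilizing. This fails for general knots; see \cite{DP1,MS}. We show that for each link type the failure is bounded.

\begin{theorem}\label{thm:grid}
For every link type $\K$ in $S^3$ there is a constant $C$ such that any grid diagram of $\K$ can be taken to any grid diagram of $\K$ of minimal size by elementary moves, at most $C$ of which are stabilizations. In particular, any two grid diagrams of $\K$ of size at most $n$ are connected through diagrams of size at most $n+C$.
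\end{theorem}

Birman and Menasco \cite{BM1} proved that closed braid representatives of an unlink can be simplified by exchange moves and destabilizations. Their Markov theorem without stabilization \cite{BM2} treats general links, using a list of further moves that depends on the braid index. These further moves can be traded for boundedly many stabilizations.

\begin{corollary}\label{cor:braid}
Let $\beta_0$ be a closed braid. There is a constant $C$ such that every closed braid of the same link type can be taken to $\beta_0$ by braid isotopies, exchange moves, destabilizations and at most $C$ stabilizations.
\end{corollary}

Lackenby \cite{La} bounded the number of Reidemeister moves between two diagrams of $\K$, and hence the crossing numbers along the way, by a polynomial that depends on $\K$. For the crossing numbers we obtain a quadratic bound, as Dynnikov did for the unknot.

\begin{corollary}\label{cor:reid}
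There are a universal constant $A$, and a constant $C$ for each link type $\K$, such that any two diagrams of $\K$ with at most $c$ crossings are related by Reidemeister moves through diagrams with at most $A(c+C)^2$ crossings.
\end{corollary}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background and preliminary results}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This section collects the tools we need. Contact structures are positive and cooriented. We refer to \cite{Ge,Gi,Ho1} for the basic theory.

\subsection{Stabilization}
For a Legendrian link $L=L_1\cup\dots\cup L_r$ in a tight rational homology sphere, put
\[
 m(L)=\left(\frac{-\tb_\Q(L_i)+\rot_\Q(L_i)}2,\ \frac{-\tb_\Q(L_i)-\rot_\Q(L_i)}2\right)_{1\le i\le r}\in\Q^{2r}.
\]
Vectors are compared coordinatewise, and adding a number means adding it to every coordinate. A single stabilization raises one coordinate by $1$. A stabilization of $L$ is determined by its value of $m$, and we denote it by $L[m]$. Thus $S^N(L)=L[m(L)+N]$. By the Bennequin inequality \cite{El,BE}, the vector $m(L)$ is bounded below on each link type.

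\begin{theorem}[Fuchs--Tabachnikov \cite{FT}, see also Ding--Geiges \cite{DG}]\label{thm:FT}
Let $\tau$ and $\tau'$ be compact, properly embedded Legendrian $1$--manifolds in a contact $3$--manifold $X$ that are smoothly isotopic relative to a neighborhood of $\partial X$. Then some stabilization of $\tau$ is Legendrian isotopic, relative to a neighborhood of $\partial X$, to some stabilization of $\tau'$.
\end{theorem}

This is usually stated for knots. The proof divides the isotopy into moves inside Darboux charts and applies without change to links and tangles.

\subsection{Convex surfaces and bypasses}
We use Giroux flexibility, Legendrian realization and edge-rounding freely, together with the following standard facts.

\begin{enumerate}
\item[(C1)] Suppose two contact structures agree near a submanifold $H$ with convex boundary, and the exterior of $H$ is cut into balls by disks with Legendrian boundary. If the disks are convex for both structures, with the same dividing sets, and both structures are tight on the balls, then they are isotopic relative to $H$ \cite{El,Gi,Ho1}.
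\item[(C2)] If a contact manifold with convex boundary is cut into tight pieces by convex disks whose boundaries have $\tb=-1$, then it is tight \cite{Co,Ho3}.
\item[(C3)] On a convex sphere with connected dividing set there are two types of attaching arcs for bypasses, which are mirror images. Each is trivial from exactly one side, and a trivial bypass always exists \cite{Ho3}.
\item[(C4)] On a convex disk with $\tb<-1$, an outermost dividing arc gives a bypass \cite{Ho1}. Pushing a Legendrian arc across a bypass attached along it is a destabilization \cite{EH}.
\end{enumerate}

Our basic model is the tight contact structure defined by
\begin{equation}\label{eq:model}
 \cos\theta\,dx-\sin\theta\,dy .
\end{equation}

\begin{lemma}\label{lem:solid}
Let $V$ be a tight solid torus with convex boundary whose dividing curves are longitudes. Give $\Omega=S^1_x\times(0,1)_y\times(a,\infty)_\theta$ the contact form \eqref{eq:model}. Suppose $V\to\Omega$ is an orientation preserving embedding onto the product of $S^1$ with a disk, taking the dividing curves to $x$--circles. Then it is smoothly isotopic to a contact embedding.
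\end{lemma}

\begin{proof}
Up to moving its boundary in an invariant neighborhood, $V$ is determined by the dividing set of a convex meridian disk, with the signs of its regions. This dividing set is a system of disjoint chords.

The structure on $\Omega$ is $S^1$--invariant, and the $(y,\theta)$--strip is divided by the lines $\cos\theta=0$. Every signed chord system is the intersection of one of these lines with an embedded disk $D$ in the strip. Indeed, one can add an outermost chord by pushing a thin finger of $D$ across the line next to the end of an existing chord. The solid torus $S^1\times D$ is tight, its boundary is convex and divided by $x$--circles, and it has a meridian disk with the given dividing set; compare \cite{Ho2}. Hence $V$ has a contact embedding into a neighborhood of $S^1\times D$ with the required oriented core and framing. The core and framing determine the smooth isotopy class of the embedding.
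\end{proof}

\begin{lemma}\label{lem:ball}
Let $O$ be a Darboux ball in a contact $3$--manifold. Let $g_t$ be a compactly supported smooth isotopy, starting at the identity, such that $g_1$ is contact on $O$. Then there is a compactly supported contactomorphism $\psi$, equal to $g_1$ on $O$, such that $\psi^{-1}g_1$ is isotopic to the identity relative to $O$ and with compact support.
\end{lemma}

\begin{proof}
By dilation, the spaces of contact and of orientation preserving embeddings of $O$ are homotopy equivalent to the corresponding frame bundles; see \cite[Section~2.6]{Ge}. Their fibers are $SO(2)$ and $SO(3)$ up to homotopy, and $\pi_1(SO(2))\to\pi_1(SO(3))$ is onto. So the path $g_t|_O$ is homotopic, with fixed ends, to a path of contact embeddings. Extend the latter to a contact isotopy $\psi_t$. The loop $\psi_t^{-1}g_t|_O$ is contractible, and parametric isotopy extension gives the claim for $\psi=\psi_1$.
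\end{proof}

\subsection{Legendrian fibers}\label{sec:fibers}
Suppose a contact manifold is an interval bundle over a surface $F$, with Legendrian fibers. Each contact plane projects to a line in $TF$, and this line turns strictly monotonically along each fiber. Let $\lambda$ be the characteristic line field of a section. Let $\mathcal C(F,\lambda)$ be the $\R$--bundle obtained from the manifold of contact elements $\mathbb P(TF)$ by taking the universal cover of each fiber, based at $\lambda$. Then the interval bundle is canonically a neighborhood of the zero section in $\mathcal C(F,\lambda)$. For a constant line field on $\R^2$ this is the model \eqref{eq:model}. We measure distances along fibers by counting turns.

Call two line fields \dfn{close} if both are transverse to a third. If $h\colon F\to F'$ is a diffeomorphism and $h^*\lambda'$ is close to $\lambda$, then the derivative of $h$ lifts to a contactomorphism
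\begin{equation}\label{eq:lift}
 \mathcal C(F,\lambda)\longrightarrow\mathcal C(F',\lambda')
\end{equation}
that moves the zero section by less than half a turn. It is the identity over any open set where $h$ is the identity and $\lambda=\lambda'$.

A surface made of fibers is called \dfn{vertical}. Its singular set consists of curves transverse to the fibers, one for each half turn, and its dividing curves run between them. Edge-rounding along a fiber can be done through vertical surfaces.

If a closed two-sided surface is transverse to a Legendrian line field, its characteristic foliation is nonsingular, so it is a union of tori. The \dfn{Lutz modification} along it inserts one full turn into each fiber of a thin neighborhood \cite{CGH}. The fibers remain Legendrian. Isotoping the surface along the fibers changes the result by an isotopy along the fibers.

\subsection{Line fields on surfaces}
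The next lemma says that, up to diffeomorphism, a line field can be complicated only inside annuli and M\"obius bands.

\begin{lemma}\label{lem:linefields}
Let $F$ be a compact surface without closed components, and let $Q\subset\Int F$ be finite. Let $\lambda_n$ be line fields on $F$ with a common germ along $\partial F$, whose tangencies to $\partial F$ are quadratic. After small perturbations away from $\partial F$, and after passing to a subsequence, there are compact subsurfaces $E_n\subset\Int F\setminus Q$ and diffeomorphisms
\[
 h_n\colon F\setminus\Int E_1\longrightarrow F\setminus\Int E_n
\]
such that
\begin{enumerate}
\item $E_n$ is a union of annuli and M\"obius bands with boundary transverse to $\lambda_n$,
\item $h_n$ is the identity near $\partial F$, it preserves $Q$, and $h_n^*\lambda_n$ is close to $\lambda_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call the tangency points and the points of $Q$ \dfn{special}. After a generic perturbation, closed leaves are hyperbolic and contain no special point, and no leaf contains two special points. By the index formula, no disk is bounded by a closed transversal, and no half-disk is bounded by a transverse arc and an arc of a leaf.

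Fix $n$. Choose a maximal family $\mathcal A$ of disjoint, pairwise non-parallel, two-sided simple closed transversals in $\Int F\setminus Q$. Its size is bounded in terms of $(F,Q)$. We claim that every compact minimal set disjoint from $\mathcal A$ is a closed leaf. Otherwise, closing up an arc of a recurrent leaf gives a simple closed transversal $\gamma$, disjoint from $\mathcal A$, that the leaf crosses infinitely often. We may take $\gamma$ two-sided, by passing to the boundary of its neighborhood if needed. By maximality, $\gamma$ cobounds an annulus with a curve of $\mathcal A$. The leaf enters and leaves this annulus through $\gamma$, cutting off a forbidden half-disk. This proves the claim.

A hyperbolic closed leaf has an annulus or M\"obius band neighborhood with transverse boundary that meets no other closed leaf. With the claim, this shows that only finitely many closed leaves miss $\mathcal A$. The boundary curves of their neighborhoods are parallel to curves of $\mathcal A$. Let $E_n$ be the union of these neighborhoods, thin neighborhoods of the curves of $\mathcal A$, and the annuli in $F\setminus Q$ between parallel boundary curves. It satisfies (1) and has a bounded number of components. Its complement contains no minimal set, so every leaf there is a compact arc or a point.

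The leaves through the special points cut $F\setminus\Int E_n$ into boundedly many families of parallel arcs. Pass to a subsequence on which this decomposition has constant combinatorial type, including the labels of the special points and of the oriented components of $\partial F$. We can then conjugate the foliations, first near the special leaves and then on each family of arcs. This gives $h_n$ with $h_n^*\lambda_n=\lambda_1$, fixing $Q$ and equal to the identity near the tangency points. Reparametrizing along leaves, we may assume that $h_n$ preserves the circles parallel to $\partial F$ in a thin collar.

Finally, cut off $h_n$ in this collar, through maps preserving these circles, so that it is the identity near $\partial F$. No change is needed near the tangency points. Where a change is made, both $h_n^*\lambda_n$ and $\lambda_1$ are transverse to the circles. Hence they are close.
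\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Legendrian links in the 1--skeleton of a triangulation}\label{sec:normal}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section and the next, $(M,\xi)$ is as in Theorem~\ref{thm:general} and $\K$ is a fixed link type. We keep the link fixed and let the contact structure vary. The goal of this section is the normal form in Proposition~\ref{prop:normal}.

\subsection{Realizations}\label{sec:real}
Choose a Legendrian representative $K$ of $\K$. Choose a triangulation of $M$, smooth away from its vertices, whose $1$--skeleton $G$ is a Legendrian graph containing $K$. Let $H$ be a standard neighborhood of $G$. Thus there is a contact vector field $Y$, tangent to $G$ and pointing out of $H$, whose backward flow takes $H$ into any given neighborhood of $G$.

In the middle of each edge we arrange that $H$ contains a \dfn{tube} $D^2\times[0,2\pi]$, with core on the edge, near which $\xi$ is given by \eqref{eq:model} and $Y=x\partial_x+y\partial_y$. This is the usual model $dp+q\,d\theta$, written in the coordinates $p+iq=e^{i\theta}(x+iy)$. We also arrange that the triangles are radial near the tubes. The rest of $H$ is a union of \dfn{vertex balls}.

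The triangles meet the exterior of $H$ in disks, called \dfn{faces}, which cut the exterior into balls, called \dfn{cells}. The boundary of a face runs along three tubes in vertical lines, which are Legendrian. By Legendrian realization on the rest of $\partial H$, we may assume that the whole boundary is Legendrian. From now on, \dfn{bounded} means bounded in terms of these choices.

A \dfn{realization} is a contact structure $\eta$ isotopic to $\xi$ such that
\begin{itemize}
\item $G$ is Legendrian, and $\eta=\xi$ near the part of $G$ in the vertex balls,
\item along the core of the tube of each edge $e$, the twisting of $\eta$ relative to the product framing is a negative integer $-\ell_e$.
\end{itemize}
We call $\ell=(\ell_e)$ its \dfn{length} and put $|\ell|=\sum_e\ell_e$. An isotopy from $\eta$ to $\xi$ carries $K$ to a Legendrian link $L(\eta)$ in $(M,\xi)$, well defined up to coarse equivalence. Its components satisfy
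\begin{equation}\label{eq:tb}
 \tb_\Q(L(\eta)_i)=\tb_\Q(K_i)-\sum_{e\subset K_i}(\ell_e-1).
\end{equation}

For each $\ell$, fix a germ $\zeta_\ell$ along $H$ by inserting $\ell_e-1$ turns into $\xi$ in the middle of each tube, that is, by replacing $\theta$ in \eqref{eq:model} with an increasing function of $\theta$. The field $Y$ is contact for every $\zeta_\ell$. A realization is \dfn{standard} if it equals $\zeta_\ell$ near $H$ and the faces are convex. By tightness, the dividing set of each face then consists of arcs, which we call \dfn{chords}.

\begin{lemma}\label{lem:real}
\begin{enumerate}
\item Every realization can be made standard, with the same length, by an isotopy preserving $G$.
\item If $L$ represents $\K$ and $\tb_\Q(L_i)\le\tb_\Q(K_i)$ for all $i$, then $L\sim L(\eta)$ for some realization $\eta$.
\item The realizations of a given length represent finitely many coarse equivalence classes of links.
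\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the neighborhood theorem for Legendrian arcs, we may assume $\eta=\zeta_\ell$ near $G$. Pull back by the backward flow of $Y$, cut off outside a neighborhood of $H$, to obtain equality near $H$. A perturbation relative to $H$ makes the faces convex.

(2) Take a diffeomorphism $\phi$, isotopic to the identity, with $\phi(K)=L$. The part of $G$ in a vertex ball is a tree, so we can isotope $\phi$ to be contact near it while keeping $\phi(K)=L$. By Legendrian approximation, the images of the edges outside $K$ can be made Legendrian with negative twisting. Rotating a vertex ball once about $K$ transfers a unit of twisting between the two adjacent edges of $K$. By the hypothesis on $\tb_\Q$, we can use this to make the twisting negative on all edges of $K$. Put $\eta=\phi^*\xi$.

(3) There are finitely many possible chord systems on the faces, so this follows from (1) and (C1).
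\end{proof}

\subsection{Reduced realizations}
A standard realization is \dfn{reduced} if there is no bypass in the exterior of $H$ attached along a vertical arc on a tube with $\ell_e\ge2$.

\begin{lemma}\label{lem:destab}
If a standard realization $\eta$ is not reduced, then there is a realization $\eta'$ whose length is obtained by decreasing one $\ell_e$ by $1$, such that $L(\eta)$ is coarsely equivalent to a stabilization of $L(\eta')$.
\end{lemma}

\begin{proof}
Extend the bypass radially to the core of the tube and push the edge across it. By (C4) this destabilizes the edge. Let $\eta'$ be the pullback of $\eta$ under this isotopy. If the edge is not in $K$, the link is unchanged.
\end{proof}

A \dfn{band} is a family of consecutive parallel chords in a face that join two different tubes. We use the same word for the rectangle they span.

\begin{lemma}\label{lem:bands}
Let $\eta$ be reduced. In each face, all but a bounded number of chords lie in at most three bands, one for each pair of tubes. The rotation numbers of $L(\eta)$ are bounded.
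\end{lemma}

\begin{proof}
Discard the chords with an endpoint on a vertex ball, or among the first or last two endpoints along a tube. Their number is bounded. A remaining chord with both ends on one tube would cut off an outermost chord, and (C4) would give a forbidden bypass. So each remaining chord joins two different tubes, and those joining the same two tubes are consecutive.

The regions between the chords of a band alternate in sign. Hence $\chi(D_+)-\chi(D_-)$ is bounded for each face $D$. Let $\sigma$ be a nowhere zero section of $\eta|_H$ that is vertical on the tubes and independent of $\eta$ on the vertex balls. The winding number of the tangent of $\partial D$ relative to $\sigma$ does not depend on $\eta$. So the Euler class of $\eta$ relative to $\sigma$ is bounded on each face. A multiple of $K_i$ bounds a fixed simplicial $2$--chain, and the winding number of its tangent relative to $\sigma$ does not depend on $\eta$ either. This bounds its rotation number.
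\end{proof}

\subsection{Sequences of reduced realizations}
Let $\eta_0,\eta_1,\ldots$ be reduced realizations whose lengths satisfy $|\ell(n)|\to\infty$. By Lemma~\ref{lem:bands} we can pass to a subsequence in which the chord systems differ only in the numbers $w_b(n)$ of chords in the bands $b$. We may also assume that each $w_b(n)$ and each $\ell_e(n)$ is constant or tends to infinity. In the second case we call the band or the edge \dfn{long}. A long band joins long edges.

Let $B$ be a cell with its corners rounded. Its dividing set $\Gamma$ is a single circle. Each of the six adjacent tubes meets $\partial B$ in a \dfn{strip}. Let $\mathcal R\subset\partial B$ be the union of the long bands and the strips of long edges. It is a train track neighborhood along which $\Gamma$ runs, and $\Gamma$ cuts $\partial B\setminus\mathcal R$ into a bounded number of pieces.

Let $q$ be a normal triangle or quadrilateral in the tetrahedron containing $B$. A \dfn{spiral annulus} of type $q$ is an annulus in $\mathcal R$, running once along $\partial q$, in which $\Gamma$ consists of two spirals. Its \dfn{width} is the total number of circuits these spirals make.

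\begin{lemma}\label{lem:spiral}
For each $n$, the sphere $\partial B$ contains a bounded number of disjoint spiral annuli that together contain all but a bounded number of its chords.
\end{lemma}

\begin{proof}
Let $c$ be the vertical line in the middle of the strip of a long edge, and let $x_1,\ldots,x_k$ be the points of $c\cap\Gamma$ in their order on $c$. Since $\eta_n$ is reduced, (C3) shows that no arc $[x_i,x_{i+2}]\subset c$ is a trivial attaching arc from inside $B$. So all these arcs have the same one of the two mirror types. Since $\Gamma$ crosses $c$ in alternating directions, this means that, for one orientation of $\Gamma$, the triple $(x_i,x_{i+2},x_{i+1})$ is positively ordered for odd $i$ and negatively ordered for even $i$. By induction, the cyclic order on $\Gamma$ is
\[
 x_1,x_3,x_5,\ldots,x_6,x_4,x_2 .
\]
Thus, apart from two \dfn{exceptional} arcs, $\Gamma\setminus c$ consists of arcs $g_i$ from $x_i$ to $x_{i+2}$. They all leave $c$ on the same side and return on the other.

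The arcs $g_i$ and $g_{i+1}$ are opposite sides of a rectangle $R_i$ of $\partial B\setminus(\Gamma\cup c)$. All but a bounded number of the $R_i$ lie in $\mathcal R$. For these, $g_i$ and $g_{i+1}$ run side by side through the same strips and bands. Hence all but a bounded number of the $g_i$ fall into a bounded number of runs of consecutive parallel arcs. Each run forms two spirals in an annulus.

Suppose that $g_{i-2},\ldots,g_{i+2}$ lie in one run, and that $g_i$ meets the middle line $c'$ of another strip at two successive points $y$ and $y'$. Unless the arc between them is exceptional for $c'$, the points $y$ and $y'$ are two steps apart on $c'$. But the points two steps from $y$ lie on $g_{i-2}$ and $g_{i+2}$. So, after discarding boundedly many arcs, each annulus crosses each strip at most once. It therefore follows a normal triangle or quadrilateral.

These annuli contain all but a bounded number of the chords in the long bands adjacent to $c$. If one of them crosses $c'$, its spirals are also a run for $c'$. It then agrees, up to a bounded number of circuits at its ends, with an annulus obtained from $c'$. Keeping one copy of each annulus and trimming the ends gives the lemma.
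\end{proof}

\begin{proposition}\label{prop:normal}
After passing to a subsequence and applying isotopies that preserve $G$ and fix the vertex balls, the following holds. There are a nonempty normal surface $\Sigma$, which is a union of tori and meets only long edges, a product neighborhood $\Sigma\times I$, and a decomposition
\[
 Z:=M\setminus\Int(\Sigma\times I)=W\cup J.
\]
Here $J$ is an $I$--bundle over a compact surface $F$. It meets $\partial Z$ in its horizontal boundary and meets $W$ in its vertical boundary, and each of its fibers joins two different normal disks of $\partial Z$ within one tetrahedron. Moreover:
\begin{enumerate}
\item $W$ contains the vertex balls in its interior, and $\eta_n=\eta_0$ near $W$,
\item the fibers of $\Sigma\times I$ and of $J$ are tangent to a line field that is Legendrian for every $\eta_n$, and $G$ meets these bundles in interior fibers,
\item the minimal number of turns of $\eta_n$ along a fiber of $\Sigma\times I$ tends to infinity.
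\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the weights.} Let $v_q(n)$ be the total width of the spiral annuli of type $q$ given by Lemma~\ref{lem:spiral}. For a long band $b$ on a cell $B$, the difference $w_b(n)-\sum_q v_q(n)$ is bounded, where the sum is over the types in $B$ that pass through $b$. Pass to a subsequence on which these differences are constant, each $v_q(n)$ is constant modulo $4$, and each $v_q(n)$ is constant or strictly increasing. Call $q$ \dfn{long} in the latter case. Dropping initial terms, we may assume that $\eta_0$ has a spiral annulus $A_q$, as wide as we wish, for each long $q$. The even integers $u_q(n)=(v_q(n)-v_q(0))/2$ satisfy
\begin{equation}\label{eq:match}
 w_b(n)-w_b(0)=2\sum_q u_q(n)
\end{equation}
for both cells adjacent to $b$. In particular, they satisfy the matching equations for normal surfaces.

\emph{Step 2: a Legendrian line field for $\eta_0$.} By Giroux flexibility, we may assume that each long band is ruled by Legendrian arcs transverse to its chords, extending the vertical lines near the tubes. Extend these to a Legendrian line field near the long tubes and bands. Then $A_q$ is a vertical annulus with two spiral dividing curves. So the contact line makes one full turn relative to the core of $A_q$. By Section~\ref{sec:fibers}, a neighborhood of most of $A_q$ is identified, preserving fibers, with a neighborhood of a tall cylinder $\partial D^2\times[0,h]$ in the model \eqref{eq:model}.

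We claim that $B$ corresponds to the inside of the cylinder. In the model there is no bypass along a fiber. Indeed, for every $k$ the solid torus $D^2\times\R/2\pi k\Z$ embeds as a neighborhood of the unknot with $\tb=-1$, which cannot be destabilized. Hence a vertical attaching arc on the boundary of the model ball is not trivial from the inside, and by (C3) it is trivial from the outside. Its type is determined by the two spirals alone. Since $\eta_0$ is reduced, the claim follows.

Near each end of the cylinder, Legendrian realize a core circle that meets the dividing set twice. These circles bound disjoint convex disks in $B$. They also bound convex disks in the model, near the two ends of $D^2\times[0,h]$. Let $P_q\subset B$ be the ball between the two disks. By Giroux flexibility and Eliashberg's uniqueness theorem for the ball \cite{El}, the identification near $A_q$ extends to a contactomorphism from $P_q$ to the model ball. Use it to extend the line field over the middle part of $P_q$, which we call the \dfn{prism}. The prisms are disjoint, and their horizontal disks are normal disks transverse to the line field.

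\emph{Step 3: recovering $\eta_n$.} Take $u_q(n)$ horizontal disks in each prism. By \eqref{eq:match}, the same number of disks arrives at the two sides of each long band. Join them in order across a thin neighborhood of the band, keeping them transverse to the fibers. Then fill in $\ell_e(n)-\ell_e(0)$ meridian disks in each long tube. This gives a closed normal surface $\Sigma_n$ transverse to the line field. It is two-sided because the weights are even, so it is a union of tori.

Let $\eta_n'$ be the Lutz modification of $\eta_0$ along $\Sigma_n$. Isotopies along the fibers preserve $G$, $H$, the faces and the cells. After such an isotopy, $\eta_n'=\zeta_{\ell(n)}$ near $H$. On a band, each inserted turn adds two singular lines and two chords. So the faces are convex for $\eta'_n$, and by \eqref{eq:match} they have the dividing sets of $\eta_n$.

To see that $\eta'_n$ is tight on a cell $B$, isotope $\Sigma_n$ along the fibers so that it meets $B$ only in horizontal disks of the prisms. The modified $P_q$ still embeds in the model \eqref{eq:model}, and the rest of $B$ is unchanged. So $B$ is tight by (C2). By (C1), $\eta_n'$ is isotopic to $\eta_n$ relative to $H$. We may therefore replace $\eta_n$ by the Lutz modification along any surface isotopic to $\Sigma_n$ along the fibers.

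\emph{Step 4: the decomposition.} Put $\Sigma=\Sigma_1$, and let $\Sigma\times I$ be a thin neighborhood made of fibers. Let $J$ be the union of the segments of fibers joining consecutive sheets of $\Sigma\times I$ within one prism, one thickened band or one tube. Sheets that are consecutive in a prism are consecutive in the adjacent bands, and likewise for bands and tubes. So, after rounding corners, $J$ is an $I$--bundle over a surface. Let $W$ be the closure of $Z\setminus J$.

The union $\mathcal N=(\Sigma\times I)\cup J$ is the usual fibered neighborhood of a normal branched surface \cite{FO}. It carries in its interior every nonnegative solution of the matching equations supported on the long types. Choose $k_n\to\infty$ with $u(n)\ge k_nu(1)$. Position $\Sigma_n$ in $\Int\mathcal N$ as the Haken sum of $k_n$ parallel copies of $\Sigma$ inside $\Sigma\times I$ and a surface with weights $u(n)-k_nu(1)$. Then $\Sigma_n$ meets each fiber of $\Sigma\times I$ at least $k_n$ times. The Lutz modifications along these surfaces satisfy (1)--(3).
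\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Shortening a reduced realization}\label{sec:shorten}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This section proves that a reduced realization of large length can be shortened at a bounded cost.

\begin{proposition}\label{prop:shorten}
There is a constant $C$ with the following property. For every reduced realization $\eta$ of length $\ell$ with $|\ell|>C$, there is a realization $\eta'$ of length $\ell'\le\ell$, $\ell'\ne\ell$, such that $S^C(L(\eta))$ is coarsely equivalent to a stabilization of $L(\eta')$.
\end{proposition}

Suppose not. Choose for each $n$ a reduced realization $\eta_n$ for which the statement fails with $C=n$. This property persists under passing to subsequences, so we may assume that the sequence is as in Proposition~\ref{prop:normal}. We will find a single local modification that applies to all $\eta_n$ with $n$ large.

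Since $M$ contains no incompressible torus, an innermost circle argument shows that $\partial Z$ is compressible in $Z$. We discard the components of $Z$ that are $I$--bundles over closed components of $F$. They have incompressible boundary, so $\partial Z$ is still compressible.

\subsection{A common piece}
Regard $F$ as a section of $J$, and let $\lambda_n$ be its characteristic line field for $\eta_n$. These line fields have a common germ along $\partial F$, which we may take to be generic. Any small perturbation of $\lambda_n$ is induced by a perturbation of the section. Apply Lemma~\ref{lem:linefields} with $Q=F\cap G$, to obtain $E_n$ and $h_n$. We renumber the subsequence from $1$, starting far enough out that each fiber of $\Sigma\times I$ has several turns.

Let $\widehat Z_n$ be $(Z,\eta_n)$ with a \dfn{collar} $\partial Z\times[0,\infty)$ attached, in which the fibers continue as Legendrian rays making infinitely many turns. Extend $G\cap Z$ along these rays to $\widehat G$. The complete fibers through $J$ form a copy of $\mathcal C(F,\lambda_n)$. Let $\widehat Z^\circ_n$ be obtained by deleting the complete fibers over $\Int E_n$.

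\begin{lemma}\label{lem:common}
For every compact $X\subset\widehat Z_1^\circ$ and all large $n$, there is a contact embedding $\iota_n\colon X\to(M,\eta_n)$ with $\iota_n^{-1}(G)=X\cap\widehat G$. It is the inclusion on $X\cap W$ and maps the rest of $X$ into $M\setminus W$. In particular, $\widehat Z_1^\circ$ is tight.
\end{lemma}

\begin{proof}
Define $\Phi_n\colon\widehat Z^\circ_1\to\widehat Z^\circ_n$ as follows. On $W$ it is the identity. On the rays over $W\cap\partial Z$ it is the canonical identification of Section~\ref{sec:fibers}. Over $F\setminus\Int E_1$ it is the lift \eqref{eq:lift} of $h_n$. These definitions agree near the fibers over $\partial F$, because $h_n$ is the identity there and $\eta_n=\eta_1$ near $W$. So $\Phi_n$ is a contactomorphism, and it preserves $\widehat G$.

The set $X$ lies within some number $k$ of turns of $W\cup F$, so $\Phi_n(X)$ lies within $k+1$ turns of $Z$. By Proposition~\ref{prop:normal}(3), for large $n$ this much of the collar embeds in $\Sigma\times I$, preserving fibers, with the collars of the two sides disjoint.
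\end{proof}

\subsection{A compressible boundary torus}
Let $J_E$ be the part of $J$ over $E_1$, and let $Z^\circ$ be the closure of $Z\setminus J_E$. Call the components of $Z^\circ\cap J_E$ \dfn{walls}. They are vertical annuli over closed transversals of $\lambda_1$. We need two observations.

First, the boundary curves of the walls are essential in $\partial Z$. Indeed, the characteristic line field of $\partial Z$ is nonsingular, and along such a curve it is homotopic to a transverse one. It follows that $\partial Z^\circ$ is a union of tori.

Second, the core of a wall, with the framing given by the wall, is not a zero-framed unknot in $M$. Indeed, if the wall is extended by a turn along the fibers, it contains a circle of singular points. This is a Legendrian core whose contact framing is the wall framing, and $\eta_1$ is tight.

\begin{lemma}\label{lem:torus}
There is a component $T$ of $\partial Z^\circ$ with a compressing disk $D\subset Z^\circ$ such that one of the following holds:
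\begin{enumerate}
\item $T$ contains no wall,
\item $T$ contains exactly one wall, and $\partial D$ meets it in one fiber.
\end{enumerate}
In both cases, the surface $T_h=T\cap\partial Z$ meets $G$.
\end{lemma}

\begin{proof}
Choose a compressing disk $D_0$ for $\partial Z$ in $Z$ that meets the walls in as few components as possible. Surgery removes circles and arcs that are inessential in the walls. An innermost remaining circle would contradict the second observation. So $D_0$ meets the walls in spanning arcs, which we may take to be fibers.

Suppose there are no such arcs, and let $T$ be the torus of $\partial Z$ containing $\partial D_0$. If $T$ contained a boundary curve of a wall, that curve would be parallel to $\partial D_0$, again contradicting the second observation. So (1) holds with $D=D_0$. The torus $T$ meets $G$ because it is a normal surface.

Otherwise, let $D$ be an outermost subdisk of $D_0$. Its boundary consists of a fiber and an arc in $\partial Z$. It cannot lie in $J_E$: the arc would then project to a null-homotopic loop in $E_1$, and lifts of such loops to the horizontal boundary are closed. So $D\subset Z^\circ$. Let $T$ be the torus of $\partial Z^\circ$ containing $\partial D$. The walls in $T$ are parallel essential annuli, and $\partial D$ crosses them once in total. This gives (2), and $T_h$ is an annulus.

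It remains to show that this annulus meets $G$. Suppose it does not. Then $T$ misses $G$, and it separates $M$. The torus of $\partial Z$ containing $T_h$ meets $G$, and the complement of $T_h$ in this torus lies on the side of $T$ opposite to $D$. Since $G$ is connected, $D$ misses $G$.

Now $M\setminus G$ retracts onto the dual graph of the triangulation. A normal disk has at most one side in each triangle, so the dual graph of the normal surface $\partial Z$ immerses in that graph. The curve $\partial D$ consists of a fiber in one tetrahedron and a path in $\partial Z\setminus G$ between two different normal disks. It is therefore represented by a nonempty reduced edge loop. So it is essential in $M\setminus G$, a contradiction.
\end{proof}

\subsection{The local modification}
Isotope $D$ off the vertex balls and make it transverse to $G$. Let $V_0$ be a thin regular neighborhood of $T\cup D$ in $Z^\circ$. It is a solid torus with a ball removed. By tightness and Giroux flexibility, we may choose its boundary sphere so that it is transverse to $G$ and can be capped off by a Darboux ball $O$. Put
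\[
 X_\infty=V_0\cup(T_h\times[0,\infty))\subset\widehat Z_1^\circ,\qquad \tau=X_\infty\cap\widehat G,
\]
and denote the contact structure on $X_\infty$ by $\eta$. The tangle $\tau$ consists of compact arcs in $V_0$ and of \dfn{rays}, which leave through the collar along fibers. By Lemma~\ref{lem:torus} there is at least one ray.

\begin{lemma}\label{lem:move}
There is an isotopy, compactly supported in $\Int X_\infty$, from the identity to a diffeomorphism $f$ such that $\tau$ is Legendrian for $f^*\eta$. Compared with $\eta$, the twisting number of $f^*\eta$ is the same on each compact arc of $\tau$ and is strictly greater on each ray.
\end{lemma}

\begin{proof}
Let $\overline X=X_\infty\cup O$ and $V=V_0\cup O$. The manifold $\overline X$ is tight, since an overtwisted disk could be moved off a Darboux ball. It is enough to find a diffeomorphism $g$ of $\overline X$, isotopic to the identity with compact support in the interior, such that
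\begin{itemize}
\item $g$ is contact near $O$ and near the compact arcs of $\tau$,
\item the rays are Legendrian for $g^*\eta$, with increased twisting numbers.
\end{itemize}
Indeed, Lemma~\ref{lem:ball}, applied to a slightly larger ball, then gives $f=\psi^{-1}g$ with $f^*\eta=g^*\eta$. We treat the two cases of Lemma~\ref{lem:torus} separately.

\emph{Case (1).} We use the observation from \cite{CGH} that a Lutz modification may be a Dehn twist in disguise. Choose coordinates $x,y\in\R/2\pi\Z$ on $T$ adapted to the homotopy class of its characteristic foliation. By Section~\ref{sec:fibers}, the collar is the region above a graph in $T\times\R$, with contact form
\[
 \cos(\theta+kx)\,dx-\sin(\theta+kx)\,dy
\]
for some integer $k\ge0$. If $k=0$, some torus $\{\theta=\text{const}\}$ in the collar is foliated by Legendrian meridians of $V$, contradicting tightness. So $k>0$.

The vector field $k\partial_\theta-\partial_x$ preserves the form, and its time $2\pi$ map is translation of $\theta$ by $2\pi k$. Cut off its contact Hamiltonian to be zero near $V$. The new time $2\pi$ map is a contactomorphism $\Psi$ of $\overline X$ that is the identity near $V$ and is this translation for large $\theta$. Let $\rho$ be a diffeomorphism preserving each fiber that is the identity near $V$ and is translation by $-2\pi k$ for large $\theta$. Put $g=\Psi\rho$.

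Then $g$ is supported in the interior of a solid torus. It is therefore isotopic to the identity with compact support. Also $g^*\eta=\rho^*\eta$, which agrees with $\eta$ near $V$ and makes $k$ fewer turns along each ray.

\emph{Case (2).} Write $T_h=S^1_x\times[0,1]_y$. Its characteristic line field is homotopic to one transverse to the $x$--circles. So the collar contains a region
\[
 \Omega=S^1\times(0,1)\times(a,\infty)
\]
with the contact form \eqref{eq:model}. The $x$--circles are longitudes of $V$, because $\partial D$ crosses the wall once. Hence the product structure of $\Omega$ extends smoothly to an identification of $\Int\overline X$ with $S^1\times(0,1)\times\R$.

Take the union of $V$ with an initial piece of the collar, push its boundary slightly inward, and round the corners. We obtain a solid torus $V'\subset\Int\overline X$ that contains $O$ and the compact arcs of $\tau$ in its interior. We may assume that $\partial V'$ contains a piece of a vertical annulus $\{y=\epsilon\}$ around a circle $\{\cos\theta=0\}$. This circle is a Legendrian longitude with twisting zero relative to $\partial V'$. Perturb $\partial V'$ to be convex, keeping this circle. By tightness, its dividing curves are then parallel to the $x$--circles.

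We now construct $g$ in two steps. First, push $V'\cup\tau$ smoothly into $\Omega$ along the $\R$ factor. By Lemma~\ref{lem:solid}, a further isotopy inside $\Omega$ makes the embedding of $V'$ contact. By Legendrian approximation, we can also make the images of the rays Legendrian. Let $g_0$ be the resulting compactly supported diffeomorphism. It has all the required properties, except that it may decrease the twisting numbers of the rays, say by at most $d_0$.

Second, choose $b$ such that $g_0$ is the identity where $\theta\ge b-1$ and $g_0(V')$ lies in $\{\theta<b\}$. Fix an integer $d>d_0$. Let $g_1$ be a compactly supported diffeomorphism of $\Omega$ that preserves each fiber and is translation by $2\pi d$ near $g_0(V'\cup\tau)\cap\{\theta\le b\}$. It is isotopic to the identity along the fibers. This translation is contact, and the rays are vertical for $\theta\ge b$. So $g_1$ keeps the tangle Legendrian and removes $d$ turns from each ray. Hence $g=g_1g_0$ is as required.
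\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:shorten}]
Truncate the collar to obtain a compact $X\subset X_\infty$ whose interior contains the support of the isotopy in Lemma~\ref{lem:move}. For large $n$, use Lemma~\ref{lem:common} to regard $X$ as a subset of $(M,\eta_n)$. It misses the vertex balls and meets $G$ in $\tau\cap X$. Extend $f$ by the identity, and put $\eta_n'=f^*\eta_n$.

The graph $G$ is Legendrian for $\eta_n'$. The length of an edge is unchanged unless the edge contains a ray, in which case it decreases by an amount bounded independently of $n$. Such an edge meets $\Sigma$, so it is long. Hence, for large $n$, the structure $\eta'_n$ is a realization whose length $\ell'$ satisfies $\ell'\le\ell(n)$ and $\ell'\neq\ell(n)$.

Apply Theorem~\ref{thm:FT} once to the tangles $\tau\cap X$ and $f(\tau\cap X)$ in $X$. Let $c$ be the total number of stabilizations made on the first tangle. It does not depend on $n$. Keeping only the arcs that belong to $K$, we see that in $(M,\eta_n)$ the link $S^c(K)$ is Legendrian isotopic to a stabilization of $f(K)$. Thus $S^c(L(\eta_n))$ is coarsely equivalent to a stabilization of $L(\eta_n')$. For large $n$ this contradicts the choice of $\eta_n$.
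\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bounded stabilization and its applications}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now prove the results stated in the introduction. The main point is that the costs of successive shortenings do not add up.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $C$ be an integer larger than the constant in Proposition~\ref{prop:shorten} and the bound on rotation numbers in Lemma~\ref{lem:bands}. By the Bennequin inequality, a bounded number of stabilizations makes any representative of $\K$ satisfy the hypothesis of Lemma~\ref{lem:real}(2). So it suffices to treat links $L=L(\eta^0)$, where $\eta^0$ is a standard realization.

Define standard realizations $\eta^j$ inductively. If $\eta^j$ is not reduced, apply Lemma~\ref{lem:destab}. If it is reduced and has $|\ell|>C$, apply Proposition~\ref{prop:shorten}. In either case make the result standard. The total length decreases, so the process ends at some $\eta^s$ with $|\ell|\le C$. Write $L^j=L(\eta^j)$ and $m^j=m(L^j)$. A step of the first kind satisfies
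\[
 m^{j+1}\le m^j,\qquad L^j\sim L^{j+1}[m^j],
\]
and a step of the second kind satisfies
\[
 m^{j+1}\le m^j+C,\qquad L^j[m^j+C]\sim L^{j+1}[m^j+C].
\]

Let $i$ be the first index for which $\eta^i$ is reduced, so that $m^i\le m^0$. Suppose $\eta^j$ is also reduced. No edge is ever lengthened, so by \eqref{eq:tb} each component of $L^j$ has $\tb_\Q$ at least that of the corresponding component of $L^i$. Their rotation numbers differ by at most $2C$. Hence
\[
 m^j\le m^i+C\le m^0+C
\]
whenever $\eta^j$ is reduced. It follows that every step takes place at a level at most $m^0+2C$. Stabilizing all steps to this common level gives
\[
 S^{2C}(L)\sim L^s[m(L)+2C].
\]

By Lemma~\ref{lem:real}(3), the link $L^s$ lies in one of finitely many coarse classes, independent of $L$. By Theorem~\ref{thm:FT}, there is a link $L_*$ that is a stabilization of a representative of each of these classes. Since $m$ is bounded below, there is $N\ge2C$ with $m(L)+N\ge m(L_*)$ for all $L$. Then
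\begin{equation}\label{eq:main}
 S^N(L)\sim L_*[m(L)+N].
\end{equation}
The right side depends only on the classical invariants of $L$. This proves the coarse statement. Note that we may replace $L_*$ by any of its stabilizations, after increasing $N$.

Now suppose $f_1,\ldots,f_k$ generate $\pi_0(\Cont_0(M,\xi))$. The links $f_i(L_*)$ have the same smooth type and classical invariants as $L_*$. By Theorem~\ref{thm:FT}, after stabilizing $L_*$ we may assume that each $f_i$ preserves its Legendrian isotopy class. Then all of $\Cont_0(M,\xi)$ preserves the isotopy class of $L_*$ and of each of its stabilizations. So \eqref{eq:main} is a Legendrian isotopy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lens}]
For $S^3$, the group of coorientation preserving contactomorphisms is connected \cite{El}, so Theorem~\ref{thm:general} applies directly.

Let $M$ be a lens space, and let $U$ be an oriented Legendrian rational unknot with maximal $\tb_\Q$. We use two results of Min. In any tight structure on $M$, such a representative of an oriented rational unknot is unique up to Legendrian isotopy \cite[Theorem~1.5]{Min}. A contactomorphism that fixes a Legendrian knot pointwise is contact isotopic to one that is the identity near the knot \cite[Lemma~2.7]{Min}. Together they show that every $f\in\Cont_0(M,\xi)$ is contact isotopic to a contactomorphism that is the identity near $U$.

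Since $U$ is a core of a Heegaard solid torus, $\K$ has a Legendrian representative $L_0$ in a standard neighborhood of $U$. A contact dilation moves $L_0$ arbitrarily close to $U$. Hence $f(L_0)$ is Legendrian isotopic to $L_0$ for every $f\in\Cont_0(M,\xi)$. By Theorem~\ref{thm:FT}, we may take $L_*$ in \eqref{eq:main} to be a stabilization of $L_0$. Then \eqref{eq:main} is a Legendrian isotopy.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:transverse}]
Take Legendrian approximations of the two links. Negative stabilization does not change the transverse push-off \cite{EH}, so we may assume that corresponding components have the same $\tb_\Q$. They then have the same $\rot_\Q$. Apply Theorem~\ref{thm:lens} and take push-offs.
\end{proof}

A grid diagram $R$ of size $n$ determines a Legendrian representative $L_+(R)$ of its link type and a Legendrian representative $L_-(R)$ of the mirror type. Their total Thurston--Bennequin numbers satisfy
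\begin{equation}\label{eq:size}
 \tb(L_+(R))+\tb(L_-(R))=-n.
\end{equation}
Every single Legendrian stabilization of one of these links is induced by a stabilization of $R$ that preserves the other; see \cite{DP1,NT}. We need the corresponding statement for destabilizations.

\begin{theorem}[Dynnikov--Prasolov \cite{DP1}]\label{thm:DP}
If $L_\pm(R)$ is a stabilization of $L$, then $R$ can be taken by elementary moves, without stabilizations, to a diagram $R'$ with $L_\pm(R')=L$ and $L_\mp(R')=L_\mp(R)$ up to Legendrian isotopy.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
Apply Theorem~\ref{thm:lens} to $\K$ and to its mirror, obtaining links $L_*^+$ and $L_*^-$ and a common integer $N$. Let $R$ be a grid diagram of $\K$, and let $r$ be the number of components. After $4Nr$ stabilizations of $R$, its two Legendrian links are $S^N(L_+(R))$ and $S^N(L_-(R))$. These are stabilizations of $L_*^+$ and $L_*^-$.

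By Theorem~\ref{thm:DP}, applied twice, we reach a diagram $R'$ with $L_\pm(R')=L_*^\pm$ without further stabilizations. By \eqref{eq:size}, the size of $R'$ depends only on $\K$. There are finitely many diagrams of $\K$ of this size, and finitely many of minimal size. Fix one sequence of elementary moves for each pair. This bounds the number of remaining stabilizations.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:braid}]
Every closed braid is associated with some grid diagram. Up to braid isotopies and exchange moves, cyclic permutations and commutations preserve the braid, and a grid stabilization or destabilization either preserves it or induces one Markov stabilization or destabilization, respectively \cite{NT}. Apply Theorem~\ref{thm:grid}, and then follow a fixed sequence of moves from a minimal diagram to a diagram for $\beta_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:reid}]
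A diagram with $c$ crossings and $r$ components is planar isotopic to a grid diagram of size $O(c+r)$. An elementary move between grid diagrams of size at most $n$ can be carried out by Reidemeister moves through diagrams with $O(n^2)$ crossings; see \cite{Dy}. The implied constants are universal, so the corollary follows from Theorem~\ref{thm:grid}.
\end{proof}

\end{document}
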